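\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand\ad{\mathsf{AD}}
\newcommand\zf{\mathsf{ZF}}
\newcommand\zfc{\mathsf{ZFC}}
\newcommand\dc{\mathsf{DC}}
\newcommand\lsa{\mathsf{LSA}}
\newcommand\R{\mathbb{R}}
\newcommand\Pw{\mathcal{P}}
\newcommand\OD{\mathrm{OD}}
\newcommand\HOD{\mathrm{HOD}}
\newcommand\coll{\mathrm{Coll}}
\newcommand\WF{\mathrm{WF}}
\newcommand\cd{\mathbf{c}}
\newcommand\divider{\begin{center}$*$\quad$*$\end{center}}

\begin{document}
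\title{Determinacy and $\infty$-Borel Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\infty$-Borel sets, i.e., the sets of reals described by Borel codes of arbitrary wellordered size. It is an open problem, and a part of Woodin's conjecture that $\ad$ implies $\ad^+$, whether the Axiom of Determinacy implies that every set of reals is $\infty$-Borel.

We prove that it does, assuming $\dc_\R$, unless there is an inner model of the Largest Suslin Axiom containing all the reals. In particular, below this level $\ad+\dc_\R$ implies that every set has the Ramsey property, and the $\infty$-Borel clause in the definition of $\ad^+$ is redundant.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Start with the basic open subsets of the Baire space $\R=\omega^\omega$ and take complements and unions repeatedly. If every union is countable, the result is a Borel set. Now allow unions indexed by arbitrary ordinals, but require that the whole construction be recorded in one wellfounded tree on an ordinal. The sets obtained in this way are called \emph{$\infty$-Borel}.

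The requirement of a single tree is what gives the notion content when the Axiom of Choice fails. Given a wellordered sequence of $\infty$-Borel sets, one may be unable to choose a tree for each term, so it is not clear that the union is $\infty$-Borel. This problem of choice is the subject of the present article.

There is an equivalent definition that is easier to use. A set $A\subset\R$ is $\infty$-Borel if, and only if, there are a set of ordinals $S$ and a formula $\phi$ such that
\[A=\{x\in\R: L[S,x]\models\phi(S,x)\}.\]
Thus, questions about $A$ can be studied by forcing over models of $\zfc$. Every \emph{Suslin} set, i.e., every projection of a tree on $\omega\times\lambda$ for an ordinal $\lambda$, is $\infty$-Borel.

\divider

Woodin's axiom $\ad^+$ is the conjunction of three statements: Dependent Choice for reals ($\dc_\R$); that every set of reals is $\infty$-Borel; and \emph{ordinal determinacy}. The last says that for every $\lambda<\Theta$, the game on $\lambda$ whose payoff is a continuous preimage of a set of reals is determined. (Here, $\Theta$ is the least nonzero ordinal which is not a surjective image of $\R$.)

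Much of the structure theory of determinacy needs $\ad^+$ rather than $\ad$, and so do the usual methods for extracting iterable models with large cardinals from determinacy. For instance, Aguilera's analysis of Borel games of length $\omega^2$ \cite{Ag} first produces models of $\ad$ and then verifies $\ad^+$ in them, using the fact that they are levels of $L(\R)$. Woodin conjectured that no such verification is ever necessary, i.e., that $\ad$ implies $\ad^+$ (see \cite{Sa,La}). He showed that a counterexample must be strong:

\begin{theorem}[Woodin; see {\cite[Section 9.1]{Wo}}]\label{woodinbound}
Assume $\zf+\ad+\dc_\R$. If $\ad^+$ fails, then there is an inner model of $\ad_\R$ containing all the reals.
\end{theorem}

Here, $\ad_\R$ asserts the determinacy of all games of length $\omega$ on $\R$; equivalently, of all games of length $\omega^2$ on $\omega$ \cite{Bl}. To our knowledge, Theorem \ref{woodinbound} is also the best published bound for the failure of the $\infty$-Borel clause alone.

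A much stronger theory is the \emph{Largest Suslin Axiom} ($\lsa$). It asserts that $\ad^+$ holds, that there is a largest Suslin cardinal $\gamma$, and that $\gamma$ belongs to the Solovay sequence. The last condition means that no surjection from $\R$ onto $\gamma$ is ordinal definable from a set of Wadge rank ${<}\gamma$. This theory lies well beyond $\ad_\R$ + ``$\Theta$ is regular,'' and it is consistent relative to a Woodin limit of Woodin cardinals; see Sargsyan and Trang \cite{ST}. Our main theorem settles the $\infty$-Borel part of the conjecture below it.

\begin{theorem}\label{main}
Assume $\zf+\ad+\dc_\R$. Then at least one of the following holds:
\begin{enumerate}
\item every set of reals is $\infty$-Borel;
\item there is an inner model of $\lsa$ containing all the reals.
\end{enumerate}
\end{theorem}

Under $\ad$, every $\infty$-Borel subset of $[\omega]^\omega$ has the Ramsey property, as one sees by adding a Mathias real \cite{Mat} to $L[S]$. Whether $\ad$ implies this property for all sets is another old problem. We obtain:

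\begin{corollary}
Assume $\zf+\ad+\dc_\R$ and that no inner model containing all the reals satisfies $\lsa$. Then every subset of $[\omega]^\omega$ has the Ramsey property, and $\ad^+$ is equivalent to ordinal determinacy.
\end{corollary}

Theorem \ref{main} follows from a description of the place where the $\infty$-Borel sets would have to end. Suppose that $A_0$ is not $\infty$-Borel. Then it is not $\infty$-Borel in $L(A_0,\R)$ either, and this model satisfies $\ad+\dc$ if $\ad+\dc_\R$ holds in $V$. It therefore suffices to prove:

\begin{theorem}\label{structure}
Assume $\zf+\ad+\dc+V=L(A_0,\R)$, where $A_0\subset\R$ is not $\infty$-Borel. Let $\Lambda$ be the class of $\infty$-Borel sets, and let $\kappa$ be the supremum of the lengths of the prewellorderings in $\Lambda$. Then:
\begin{enumerate}
\item $\Lambda$ is the class of Suslin sets, and $\kappa$ is regular.
\item $\Lambda=\Gamma\cap\check\Gamma$ for a pointclass $\Gamma$ which has the prewellordering property and is closed under $\forall^\R$ and countable unions, but not under $\exists^\R$.
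\item For stationarily many $\gamma<\kappa$, there is an inner model of $\lsa$ containing all the reals whose largest Suslin cardinal is $\gamma$.
\end{enumerate}
\end{theorem}

The idea is the following. A complete set in $\Gamma$ is a wellordered union of $\infty$-Borel sets, and we try to define codes for its initial segments by induction. If a real parameter is needed at some step, we can eliminate it by Baire category, provided that the suitable parameters form a set which we have already coded. We then consider a game in which, whichever player wins, the winning strategy supplies suitable parameters at each stage where new reals become ordinal definable. Hence, the induction can stop only at a stage where none do, and such a stage gives a model of $\lsa$.

Several ingredients have earlier sources. The use of category to remove codes for ordinals goes back to Kechris and Woodin \cite{KW}. The pointclass $\Gamma$ and the link between its boundedness and closure properties come from Steel \cite{St81}, and the game in Sublemma \ref{compare} is modeled on the one he used to compare jump operators \cite{St82}. The Suslin representations in Section \ref{sectsuslin} adapt the proof, due to Becker \cite{Be} and Woodin, that uniformization yields scales under $\ad+\dc$ (see \cite{La}), together with a coding device in the style of Harrington and Kechris \cite{HK}. Ultraproducts of Vop\v{e}nka algebras were introduced by Woodin.

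We do not prove Woodin's conjecture. We assume $\dc_\R$, we do not derive ordinal determinacy, and we have not been able to refute the configuration in Theorem \ref{structure}. This leaves the following questions:

\begin{question}
Is the configuration in Theorem \ref{structure} contradictory?
\end{question}

\begin{question}
Assume $\ad+\dc_\R$ and that there is no inner model of $\lsa$. Must ordinal determinacy hold?
\end{question}

\divider

Section \ref{sectprelim} collects facts about codes. Section \ref{sectmain} contains the induction described above and proves parts (1) and (2) of Theorem \ref{structure}, apart from one lemma, whose proof occupies Section \ref{sectsuslin}. Part (3) is proved in Section \ref{sectlsa}.

\section{Preliminaries}\label{sectprelim}

From now on we work in $\zf+\ad+\dc$. We identify finite and countable sequences of reals with reals in a recursive way. For a Turing degree $d$, $\R_d$ is the set of reals recursive in $d$, and $L[S,d]$ is $L[S,t]$ for any $t\in d$. We write $\forall^*d$ for ``on a cone of degrees.'' A set is $\OD_p$ if it is ordinal definable from $p$.

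We shall use the following standard consequences of $\ad$ freely; see \cite{Mo,Ja,La}.
\begin{enumerate}
\item Every subset of a Polish space has the Baire property, and wellordered unions of meager sets are meager. Wellorderable sets of reals are countable, and $\omega_1$ is Mahlo in every inner model of $\zfc$.
\item (Martin) The cone filter $\mu$ is a countably complete ultrafilter on the degrees. If $\bigcup_nX_n$ is cofinal in the Turing degrees, then some $X_n$ contains all branches of a pointed perfect tree $P$. Such a tree has branches in every degree above that of $P$. By $\dc$, the ultrapower of the ordinals by $\mu$ is wellfounded.
\item (Wadge) For all $X,Y\subset\R$, either $X\leq_WY$ or $Y\leq_W\R\setminus X$. The Wadge hierarchy has length $\Theta$.
\item (Coding Lemma) Let $\preceq$ be a prewellordering with rank function $\pi$ and length $\lambda$, and let $Y_\xi$, for $\xi<\lambda$, be nonempty sets of reals. Then there is a set of pairs $(x,y)$, projective in $\preceq$, such that $y\in Y_{\pi(x)}$ for each pair and every $\xi<\lambda$ occurs as some $\pi(x)$. Moreover, a single set projective in $\preceq$ has among its sections all sets $\{(x,y):(\pi(x),\pi(y))\in X\}$, for $X\subset\lambda^2$.
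\item The Suslin sets are closed under continuous preimages, countable unions and intersections, and both real quantifiers. Suslin relations can be uniformized.
\end{enumerate}

It will be convenient to use codes of a particular shape.

\begin{definition}
A \emph{code} $c$ on an infinite ordinal $\alpha$ consists of a partial order on a subset of $\alpha$, a sequence $\langle D_\xi:\xi<\alpha\rangle$ of downward closed sets of conditions, and an assignment of a partial function $s(p)$ from $\omega$ to $\omega$ to each condition $p$, with $s(q)\supset s(p)$ whenever $q\leq p$.

A set $H$ of conditions is \emph{$x$-stable} if for each $p\in H$ we have $s(p)\subset x$ and, for each $\xi<\alpha$, there is $q\leq p$ in $H\cap D_\xi$. We let $E(c)$ be the set of all reals $x$ for which there is a nonempty $x$-stable set, and call $c$ a code \emph{for} $E(c)$.
\end{definition}

We regard codes as sets of ordinals. The largest $x$-stable set is obtained by discarding offending conditions in a transfinite recursion. Hence, the statement $x\in E(c)$ is absolute to inner models containing $c$ and $x$, and $E(c)$ is $\infty$-Borel.

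If $\alpha$ is countable, then $x\in E(c)$ if, and only if, some filter $G$ meets every $D_\xi$ and satisfies $s(p)\subset x$ for all $p\in G$. A surjection $w:\omega\to\alpha$ determines a copy of $c$ on $\omega$. Codes $r$ on $\omega$ are essentially reals, and $E(r)$ is $\Sigma^1_1(r)$ uniformly in $r$.

\begin{lemma}\label{ultra}
Let $d\mapsto c_d$ assign codes to the degrees in a cone. Then $\{x:\forall^*d\ x\in E(c_d)\}$ has a code which is ordinal definable from this assignment.
\end{lemma}
\begin{proof}
Let $c$ be the ultraproduct of the $c_d$ by $\mu$, where $s([p])(n)=m$ means that $s(p_d)(n)=m$ on a cone. By countable completeness, $s([p])\subset x$ if, and only if, $s(p_d)\subset x$ on a cone.

If $x\in E(c_d)$ on a cone, the ultraproduct of the largest $x$-stable sets is $x$-stable; no choice is needed, because conditions are ordinals. Otherwise, on a cone, each condition $p$ of $c_d$ is discarded at some stage $r_d(p)$. A nonempty $x$-stable set for $c$ would contain a condition $[p]$ minimizing $[d\mapsto r_d(p_d)]$. But either $s([p])\not\subset x$, or there is $[\xi]$ such that every extension of $[p]$ in $D_{[\xi]}$ has a smaller value. Both contradict stability.
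\end{proof}

\begin{lemma}\label{vopenka}
Let $S$ be a set of ordinals, $d$ a degree, $N=\HOD_S^{L[S,d]}$, and $\psi$ a formula with parameters in $N$. There is a code $c$, defined uniformly from these data, such that:
\begin{enumerate}
\item if $x\in L[S,d]$ and $N[x]\models\psi(x)$, then $x\in E(c)$;
\item every $x\in E(c)$ lies in a generic extension of $N$ and satisfies $N[x]\models\psi(x)$.
\end{enumerate}
Moreover, $L[S,d]$ is a generic extension of $N$, and both the poset used for this and the ordinal underlying $c$ have size at most $|V_{\omega+4}|$ in $L[S,d]$.
\end{lemma}
\begin{proof}
In $L[S,d]$, let $\mathbb Q$ be the Vop\v{e}nka algebra of nonempty $\OD_S$ sets of reals, copied onto an ordinal. Each $x\in L[S,d]$ determines an $N$-generic filter $G_x=\{p:x\in p\}$, and $x$ is the value of a fixed name $\dot x$. If $t\in d$, then $N[G_t]=L[S,d]$.

Let $p_0=\{x\in L[S,d]:N[x]\models\psi(x)\}$. If $p_0$ is empty, use the empty poset. Otherwise, let $c$ consist of $\mathbb Q$ below $p_0$ and all its dense open subsets in $N$, with $s(p)$ recording the digits common to all members of $p$. For $x\in p_0$, the filter $G_x$ witnesses (1). Each condition below $p_0$ belongs to such a $G_x$, so $p_0$ forces $N[\dot x]\models\psi(\dot x)$. A filter witnessing $x\in E(c)$ is $N$-generic and interprets $\dot x$ as $x$, which gives (2).
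\end{proof}

Let $B=\{x:L[S,x]\models\phi(S,x)\}$, where $\phi$ may have ordinal parameters. Lemma \ref{vopenka} gives codes $c_d$ on countable ordinals such that
\[B\cap\R_d\subset E(c_d)\subset B.\]
We call them the \emph{approximations} to $B$. By Lemma \ref{ultra}, $B$ has an $\OD_S$ code. Thus, a set is $\infty$-Borel if, and only if, it has a code. Note also that if $E(c_d)\neq\varnothing$, then a copy of $c_d$ on $\omega$ canonically determines a filter meeting all of its dense sets, and hence a point of $B$.

We shall need the following known results. For (1), see \cite{CK,La}; for (2), see \cite[Fact 2.5]{CJ}; for (3) and (4), see \cite{La}.

\begin{theorem}[Woodin; (4) with Steel]\label{facts}
Let $S$ be a set of ordinals.
\begin{enumerate}
\item Every set of reals which is $\OD_S$ in $L(S,\R)$ has an $\OD_S$ code.
\item If $\ad^+$ holds and $V=L(\Pw(\R))$, then every $\OD_S$ set of reals has an $\OD_S$ code.
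\item If $B\subset\R$ and every set of reals in $L(B,\R)$ is Suslin in $V$, then $L(B,\R)\models\ad^+$.
\item If $\ad^+$ holds, then the Suslin cardinals are closed below $\Theta$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Steel \cite{St81}; see also \cite{KSS} and {\cite[Section 2]{Ja}}]\label{steel}
Let $\Lambda\neq\Pw(\R)$ be a nonempty class of sets of reals closed under continuous preimages, complements, countable unions, and real quantifiers. Then $\Lambda=\Gamma\cap\check\Gamma$ for a nonselfdual pointclass $\Gamma$ which is closed under $\forall^\R$ and has the prewellordering property.
\end{theorem}

The next lemma is our means of removing real parameters from codes.

\begin{lemma}\label{generic}
Let $\alpha$ be a countably infinite ordinal and let $\langle B_\beta:\beta<\rho\rangle$ be a sequence of sets of reals. Suppose that to each surjection $w:\omega\to\alpha$ we have assigned a code $c_w$ for one of the $B_\beta$. Then one of the sets $E(c_w)$ has a code which is ordinal definable from the sequence and the assignment.
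\end{lemma}
\begin{proof}
The surjections are comeager in $\alpha^\omega$. Since wellordered unions of meager sets are meager, there is a least pair $(\beta,q)$, with $q\in\alpha^{<\omega}$, such that $E(c_w)=B_\beta$ for comeager many $w\supset q$. Define a $\coll(\omega,\alpha)$-name by
\[\dot c=\{(\xi,p):\xi\in c_w\text{ for comeager many }w\supset p\}.\]
For each $\xi$, the sets $c_w$ and $\dot c^{\,w}$ agree about $\xi$ for comeager many $w$. Taking a wellordered intersection, we see that $c_w=\dot c^{\,w}$ for comeager many $w$. For each real $x$, comeager many $w$ are also generic over $L[\dot c,x]$. It follows that
\[x\in B_\beta\quad\text{if, and only if,}\quad L[\dot c,x]\models\text{``$q$ forces $x\in E(\dot c)$.''}\]
By the remark after Lemma \ref{vopenka}, $B_\beta$ has a code which is ordinal definable from $\dot c$.
\end{proof}

\section{Determinacy and $\infty$-Borel sets}\label{sectmain}

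For the rest of the article we assume the hypotheses of Theorem \ref{structure} and use its notation. By Theorem \ref{facts}(1), $\Lambda$ contains every set of reals in every model $L(S,\R)$. By $\dc$, countably many sets in $\Lambda$ lie in one such model. Thus, Theorem \ref{steel} applies, and we fix $\Gamma$ as given there. It has a universal set $\mathcal U$, and it is closed under countable intersections. Put
\[U=\{\langle e,x\rangle:(e,\langle e,x\rangle)\in\mathcal U\}.\]
This is a $\Gamma$-complete set, so $U\notin\Lambda$.

Fix a $\Gamma$-norm $\varphi$ from $U$ onto an ordinal $\rho$. As usual, $x\leq^*y$ means that $x\in U$ and either $y\notin U$ or $\varphi(x)\leq\varphi(y)$, and $x<^*y$ is defined with the strict inequality. Both relations are in $\Gamma$. For $\beta\leq\rho$, let
\[U_\beta=\{x\in U:\varphi(x)<\beta\},\qquad W_\beta=\{(x,y)\in U_\beta\times U_\beta:\varphi(x)\leq\varphi(y)\}.\]
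The sets $\{x:x<^*y\}$ and $\{x:x\leq^*y\}$ are in $\Lambda$ for all $y\in U$. Hence, $U_\beta\in\Lambda$ for $\beta<\rho$, and $\rho$ is a limit ordinal. A subset of $U$ is \emph{bounded} if it is contained in $U_\beta$ for some $\beta<\rho$.

Every set in $\Lambda$ is a continuous preimage of $U$, and every code is ordinal definable from $A_0$ and a real. We may therefore fix a function $\cd$ from reals to codes such that each set in $\Lambda$ is $E(\cd(z))$ for some $z$.

\begin{lemma}\label{solovay}
\begin{enumerate}
\item Every analytic subset of $U$ is bounded.
\item Let $X\subset\R$ and let $\nu:X\to\rho$ be bounded below $\rho$ on each analytic subset of $X$. Let $Y_\beta$, for $\beta<\rho$, be nonempty sets of reals. Then there is a continuous $\tau$ such that, for each $x\in X$, $\tau(x)\in Y_\beta$ for some $\beta>\nu(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f:\R\to U$ were continuous with unbounded range, then $u\in U$ would be equivalent to $\exists r\,\neg(f(r)<^*u)$, so that $U\in\check\Gamma$. This proves (1).

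For (2), consider Solovay's game. Player I plays $x$, Player II plays $y$, and Player II wins if $x\notin X$ or $y\in Y_\beta$ for some $\beta>\nu(x)$. The plays of a winning strategy for Player I would form an analytic subset of $X$, and Player II could defeat it by playing a fixed element of a sufficiently late $Y_\beta$. So Player II has a winning strategy.
\end{proof}

\begin{lemma}\label{bounded}
Every subset of $U$ which belongs to $\Lambda$ is bounded.
\end{lemma}
\begin{proof}
Let $X$ be the set of codes $r$ on $\omega$ with $E(r)\subset U$, and let $\nu(r)$ be least such that $E(r)\subset U_{\nu(r)}$. If $Q\subset X$ is analytic, then so is $\bigcup_{r\in Q}E(r)$, so $\nu$ is bounded on $Q$. By Lemma \ref{solovay}, there is $\tau$ such that, for each $r\in X$, $\cd(\tau(r))$ is a code for some $U_\beta\supset E(r)$ with $\beta<\rho$.

Suppose $D\in\Lambda$ is an unbounded subset of $U$, and let $c_d$ be its approximations. Each surjection $w$ from $\omega$ onto the ordinal underlying $c_d$ gives a copy $r_w\in X$ of $c_d$. Apply Lemma \ref{generic} to $w\mapsto\cd(\tau(r_w))$. We obtain, uniformly in $d$, a code $c'_d$ for some $U_\beta\supset D\cap\R_d$. Since $D$ is unbounded,
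\[U=\{x:\forall^*d\ x\in E(c'_d)\}.\]
Lemma \ref{ultra} now gives $U\in\Lambda$, a contradiction.
\end{proof}

\begin{lemma}\label{closure}
$\Gamma$ is closed under countable unions, $W_\beta\in\Lambda$ for all $\beta<\rho$, and $\rho=\kappa$ is regular.
\end{lemma}
\begin{proof}
We begin with finite unions. It suffices to show that the set
\[Z=\{(a,b):a\in U\text{ or }b\in U\}\]
is in $\Gamma$. For $(a,b)\in Z$, let $\nu(a,b)$ be the least norm of a member of $\{a,b\}\cap U$. Suppose $(f_0,f_1):\R\to Z$ is continuous. The sets
\[\{r:f_0(r)\leq^*f_1(r)\}\quad\text{and}\quad\{r:f_1(r)<^*f_0(r)\}\]
are complementary and in $\Gamma$, hence in $\Lambda$. Their images under $f_0$ and $f_1$, respectively, are subsets of $U$ in $\Lambda$, so they are bounded. Thus, $\nu$ is bounded on analytic subsets of $Z$.

Lemma \ref{solovay} gives a continuous $\tau$ such that $\tau(a,b)\in U$ and $\varphi(\tau(a,b))>\nu(a,b)$ for all $(a,b)\in Z$. The sets $Z_\beta=\{(a,b)\in Z:\nu(a,b)<\beta\}$ are in $\Lambda$. So the same lemma gives a continuous $\tau'$ such that, for $u\in U$, the section of $\mathcal U$ at $\tau'(u)$ is $Z_\beta$ for some $\beta>\varphi(u)$. Then $(a,b)\in Z$ if, and only if,
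\[\tau(a,b)\in U\quad\text{and}\quad\big(\tau'(\tau(a,b)),\langle a,b\rangle\big)\in\mathcal U.\]
Hence, $Z\in\Gamma$.

For countable unions, write $\vec a^{\,+}$ for the sequence $\vec a\in\R^\omega$ without its first term $a_0$. The set of all $\langle e,\vec a\rangle$ such that
\[a_0<^*\langle e,\vec a\rangle\quad\text{or}\quad\langle e,\vec a^{\,+}\rangle<^*\langle e,\vec a\rangle\]
is in $\Gamma$. Let it be the section of $\mathcal U$ at $e^*$, and put $m(\vec a)=\langle e^*,\vec a\rangle$. By the definition of $U$,
\[m(\vec a)\in U\quad\text{if, and only if,}\quad a_0<^*m(\vec a)\text{ or }m(\vec a^{\,+})<^*m(\vec a).\]
If $m(\vec a)\in U$, induction on its norm shows that some $a_n$ is in $U$. If $m(\vec a)\notin U$, then $a_0\notin U$ and $m(\vec a^{\,+})\notin U$, so no $a_n$ is in $U$. This proves closure under countable unions.

For $\beta<\rho$, the set $W_\beta$ is in $\Gamma$. So is its complement, which is defined by ``$y\notin U_\beta$ or $y<^*x$.'' Thus, $W_\beta\in\Lambda$, and $\rho\leq\kappa$. If the cofinality of $\rho$ were less than $\kappa$, the Coding Lemma would give an unbounded subset of $U$ in $\Lambda$, contrary to Lemma \ref{bounded}. So $\rho=\kappa$ is regular.
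\end{proof}

\begin{lemma}\label{suslin}
\begin{enumerate}
\item For every set of ordinals $S$, we have $\Lambda\not\subset L(S,\R)$ and $\Theta^{L(S,\R)}<\kappa$.
\item Every set in $\Lambda$ is Suslin.
\end{enumerate}
\end{lemma}

We postpone the proof of Lemma \ref{suslin} to Section \ref{sectsuslin}. Together with Lemma \ref{closure}, it gives part (1) of Theorem \ref{structure}.

\begin{definition}
For $\gamma<\kappa$, let $M_\gamma=L(W_\gamma,\R)$. For a real $t$, let $C_\gamma(t)$ be the set of reals which are ordinal definable in $M_\gamma$ from $W_\gamma$ and $t$, and let $C_{<\gamma}(t)=\bigcup_{\beta<\gamma}C_\beta(t)$. We call $\gamma$ \emph{active} if $C_\gamma(t)\not\subset C_{<\gamma}(t)$ for some $t$.
\end{definition}

All sets of reals in $M_\gamma$ are in $\Lambda$. By Lemma \ref{suslin} and Theorem \ref{facts}(3), $M_\gamma\models\ad^+$. The central result of this section is:

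\begin{theorem}\label{inactive}
The ordinals which are not active form a stationary subset of $\kappa$.
\end{theorem}

We first set up the induction. Let $p$ be a parameter from which $\varphi$ and $\cd$ are ordinal definable. Say that $\beta\leq\kappa$ is \emph{$p$-named} if $W_\beta$ has an $\OD_p$ code.

\begin{lemma}\label{named}
There is a largest $p$-named ordinal, and it is less than $\kappa$. Moreover, let $Y$ be a nonempty set with an $\OD_p$ code, let $F$ be an $\OD_p$ function, and let $\beta<\kappa$. Then $\beta$ is $p$-named if either of the following holds:
\begin{enumerate}
\item for a cone of $d$, if $r$ is a copy on $\omega$ of the approximation $c_d$ to $Y$, then $F(r)$ is a code for some $W_\delta$ with $\delta\geq\beta$;
\item for every $y\in Y$, $F(y)$ is a code for some $W_\delta$ with $\delta\geq\beta$.
\end{enumerate}
Here, the approximations are computed from an $\OD_p$ code for $Y$.
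\end{lemma}
\begin{proof}
If $c$ is a code for $W_\delta$ and $\beta\leq\delta$, then $W_\beta$ is $\OD_c$ in $L(c,\R)$. By Theorem \ref{facts}(1), the $p$-named ordinals form an initial segment. This segment is closed: the sequence of least $\OD_p$ codes for the $W_\beta$ below a limit is itself $\OD_p$, and Theorem \ref{facts}(1) applies to it. Since $U\notin\Lambda$, the ordinal $\kappa$ is not $p$-named. This proves the first assertion.

Assume (1). For a cone of $d$, Lemma \ref{generic} gives a code for some $W_\delta$ with $\delta\geq\beta$ which is ordinal definable from $p$ and $d$. Hence, $W_\beta$ has such a code too. Take the least one for each $d$ and apply Lemma \ref{ultra}. The result is an $\OD_p$ code for $W_\beta$.

Finally, (2) reduces to (1). On a cone we have $E(c_d)\neq\varnothing$, and then a copy of $c_d$ on $\omega$ determines a point of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inactive}]
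For $\gamma<\kappa$, let $Z_\gamma$ be the set of triples $(t,y,z)$ such that:
\begin{enumerate}
\item $y\in C_\gamma(t)\setminus C_{<\gamma}(t)$;
\item in $M_\gamma$, the set $W_\gamma$ has a code which is ordinal definable from $W_\gamma$ and $z$.
\end{enumerate}
The first clause makes the sets $Z_\gamma$ pairwise disjoint. Some $z$ satisfies the second clause, because $M_\gamma\models\ad^+$. So $Z_\gamma$ is nonempty whenever $\gamma$ is active.

Let $Z=\bigcup_{\gamma<\kappa}Z_\gamma$. For $r=(t,y,z)\in Z_\gamma$, put $\nu(r)=\gamma$, and let $c_r$ be the least code as in (2). Thus, $r\mapsto c_r$ is ordinal definable from $\varphi$, and $c_r$ is a code for $W_{\nu(r)}$.

The essential feature of these sets is that $\langle Z_\beta:\beta\leq\gamma\rangle$, including its last term, is definable in $M_\gamma$ from $W_\gamma$. It is therefore $\OD_c$ in $L(c,\R)$, for any code $c$ for $W_\gamma$.

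Consider the game in which Player I plays a real $r$ and Player II plays a real $u$, digit by digit. Player II wins if, and only if,
\[r\notin Z,\quad\text{or}\quad u\in U\text{ and }\varphi(u)>\nu(r).\]
Let $s$ be a winning strategy for one of the players.

Now let $K\subset\kappa$ be closed and unbounded. By Lemma \ref{solovay}, there is $\tau$ such that, for each $u\in U$, $\cd(\tau(u))$ is a code for some $W_\delta$ with $\varphi(u)<\delta\in K$. Fix $u_0\in U$, put
\[p=(\varphi,\cd,K,\tau,s,u_0),\]
and let $\gamma$ be the largest $p$-named ordinal. We show that $\gamma\in K$ and that $\gamma$ is not active.

Applying Lemma \ref{named}(2) to $Y=\{u_0\}$ and $F=\cd\circ\tau$, we see that $\gamma>0$. If $\beta<\gamma$, then $Y=\{u\in U:\varphi(u)=\beta\}$ has an $\OD_p$ code. With the same $F$, it follows that the least element of $K$ above $\beta$ is $p$-named, and so is at most $\gamma$. Since $K$ is closed, $\gamma\in K$.

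Suppose that $s$ is a winning strategy for Player I. The set $Q$ of all reals $r$ which it produces is $\Sigma^1_1(s)$ and contained in $Z$. Since Player II may play any element of $U$, the function $\nu$ is unbounded on $Q$. Hence,
\[Y=Q\setminus\bigcup_{\beta\leq\gamma}Z_\beta\]
is nonempty. It has an $\OD_p$ code, by the feature noted above and Theorem \ref{facts}(1). For each $r\in Y$, $c_r$ is a code for some $W_\delta$ with $\delta>\gamma$. By Lemma \ref{named}(2), $\gamma+1$ is $p$-named, a contradiction.

So $s$ is a winning strategy for Player II. Suppose that $\gamma$ is active. Then $Y=Z_\gamma$ is nonempty and has an $\OD_p$ code. For each $r\in Y$, the reply $s(r)$ belongs to $U$ and has norm greater than $\gamma$. So $\cd(\tau(s(r)))$ is a code for some $W_\delta$ with $\delta>\gamma$. Again $\gamma+1$ is $p$-named, a contradiction.
\end{proof}

The same induction completes the proof of part (2) of Theorem \ref{structure}.

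\begin{proposition}
$\Gamma$ is not closed under $\exists^\R$.
\end{proposition}
\begin{proof}
Suppose it is. Let $X$ be the set of codes $r$ on $\omega$ such that $E(r)$ meets $U$, and let $\nu(r)$ be the least norm of a point of $E(r)\cap U$. If $\nu$ were unbounded on an analytic $Q\subset X$, then $u\in U$ would be equivalent to
\[\exists r\in Q\ \forall x\,\big(x\notin E(r)\text{ or }\neg(x<^*u)\big),\]
which is a $\check\Gamma$ condition. So Lemma \ref{solovay} gives $\tau$ such that, for $r\in X$, $\cd(\tau(r))$ is a code for some $W_\delta$ with $\delta>\nu(r)$.

Let $p=(\varphi,\cd,\tau)$, and let $\gamma$ be the largest $p$-named ordinal. The set $Y=\R\setminus U_\gamma$ has an $\OD_p$ code. For a cone of $d$, its approximation $E(c_d)$ meets $U$ and is disjoint from $U_\gamma$. By Lemma \ref{named}(1), $\gamma+1$ is $p$-named, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{suslin}}\label{sectsuslin}

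We use nothing from Section \ref{sectmain} beyond Lemma \ref{closure}. For $B\subset\R$, define the jump
\[J_B(t)=t\oplus\{e:\{e\}^t\text{ is total and belongs to }B\}.\]
If $B$ has a code in $L[S]$, or is a section of a set which does, then $J_B(t)\in L[S,t]$ on a cone. Our first step is a partial converse.

\begin{sublemma}\label{envelope}
If $J_B(t)\in L[S,t]$ for all $t\geq_Tz$, then $B$ is $\infty$-Borel.
\end{sublemma}
\begin{proof}
Let $\iota(t)<\omega_1$ be the least inaccessible cardinal of $L[S,t]$. Call $\sigma$ \emph{Solovay over $t$} if it is the set of reals of a $\coll(\omega,{<}\iota(t))$-generic extension of $L[S,t]$. We use two standard facts about the L\'evy collapse.
\begin{itemize}
\item The truth in $L(S,\sigma)$ of a statement about $S$, ordinals, and reals of $L[S,t]$ is the same for all $\sigma$ which are Solovay over $t$.
\item If $\sigma$ is Solovay over $t$ and $t\leq_Tt'\in\sigma$, then $\sigma$ is Solovay over $t'$. Moreover, every set which is Solovay over $t'$ is Solovay over $t$.
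\end{itemize}

Let $\sigma$ be Solovay over some $t\geq_Tz$. Every surjection $w:\omega\to\sigma$ computes $z$, so $B\cap\sigma\in L[S,w]$. Taking two such surjections which are mutually generic over $L(S,\sigma)$, we conclude that $B\cap\sigma\in L(S,\sigma)$.

Let $X^\sigma_\xi$ be the $\xi$th $\OD_S$ subset of $\sigma^2$ in $L(S,\sigma)$. Then $B\cap\sigma$ is a section of some $X^\sigma_\xi$. Let $\xi(t)$ be the least $\xi$ for which this happens for some $\sigma$ Solovay over $t$, and call such a $\sigma$ \emph{optimal} over $t$. The ordinal $\xi(t)$ depends only on the degree of $t$. By the second fact above:
\begin{equation}\label{optimal}
\begin{gathered}
\text{if $\sigma$ is optimal over $t$ and $t\leq_Tt'\in\sigma$,}\\
\text{then $\xi(t')=\xi(t)$ and $\sigma$ is optimal over $t'$.}
\end{gathered}
\end{equation}

Consider the reals $t=t_0\oplus t_1\geq_Tz$ such that, for some optimal $\sigma$ over $t$, $B\cap\sigma$ is the section of $X^\sigma_{\xi(t)}$ at $t_1$. By \eqref{optimal}, they are cofinal in the degrees, so they include all branches of a pointed perfect tree $P$. For $t\in[P]$ and $y\leq_Tt$, the first fact shows that $y\in B$ is equivalent to $(t_1,y)\in X^\sigma_{\xi(t)}$ for \emph{every} $\sigma$ Solovay over $t$.

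Now let $d$ compute $P$ and $z$, let $y\in\R_d$, and let $\sigma$ be optimal over $d$. The branches of $P$ in $\sigma$ are Turing cofinal in $\sigma$, and those which compute $d$ satisfy $\xi(t)=\xi(d)$. Hence, $y\in B$ if, and only if,
\begin{equation}\label{local}
L(S,\sigma)\models\exists r\ \forall t\in[P]\,\big(r\leq_Tt\to(t_1,y)\in X_{\xi(d)}\big).
\end{equation}

Let $N=\HOD_{S,P}^{L[S,d]}$. By Lemma \ref{vopenka}, $L[S,d]$ is a generic extension of $N[y]$ by a poset of size ${<}\iota(d)$. So $\sigma$ is also the set of reals of a $\coll(\omega,{<}\iota(d))$-extension of $N[y]$, and \eqref{local} holds if, and only if, it is forced over $N[y]$. Lemma \ref{vopenka} therefore gives, uniformly in $d$, a code $c_d$ such that $E(c_d)\cap\R_d=B\cap\R_d$. Apply Lemma \ref{ultra}.
\end{proof}

\begin{sublemma}\label{compare}
Let $S$ be a set of ordinals. For a cone of $t$, every $y\subset\omega$ in $L[S,t]$ has the form $\{n:u_n\in U\}$, for some sequence $\langle u_n:n<\omega\rangle$ recursive in $t$.
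\end{sublemma}
\begin{proof}
Suppose instead that there is a counterexample for every $t$ in a cone. Let $y_\xi(x)$ be the $\xi$th subset of $\omega$ in $L[S,x]$, or $\varnothing$ if there is none. For $d$ in the cone, let $g(d)$ be the least $\xi$ such that $y_\xi(t)$ is a counterexample for some $t\in d$. Put $g(d)=0$ outside the cone.

Consider the game in which Player I plays $k\in\omega$ and a real $x$, and Player II plays two reals $u$ and $z$. Let $d$ be the degree of the whole play. Player II wins if, and only if, the statements $k\in y_{g(d)}(x)$ and $u\in U$ have the same truth value.

Suppose Player II has a winning strategy. Take $d$ in the cone computing it, and $t\in d$ such that $y_{g(d)}(t)$ is a counterexample. If Player I plays $(k,t)$, the play has degree $d$, and the replies $u_k$ form a sequence recursive in $t$. Then $y_{g(d)}(t)=\{k:u_k\in U\}$, a contradiction.

Suppose Player I has a winning strategy, and let $t$ compute it. For each total $\{e\}^t$, let Player II play $(\{e\}^t,t)$. The play has the degree $d$ of $t$, and the reply $(k_e,x_e)$ is recursive in $t$ uniformly in $e$. We have $\{e\}^t\in U$ if, and only if, $k_e\notin y_{g(d)}(x_e)$. Thus, $J_U(t)\in L[S,t]$ on a cone. By Sublemma \ref{envelope}, $U\in\Lambda$, a contradiction.
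\end{proof}

\begin{sublemma}\label{jump}
For every set of ordinals $S$, there is $D\in\Lambda$ such that, on a cone of $t$, every real in $L[S,t]$ is recursive in $J_D(t)$.
\end{sublemma}
\begin{proof}
Let $R$ be the set of pairs $(t,y)$ such that $t$ is in the cone of Sublemma \ref{compare} and $y\in\Pw(\omega)\cap L[S,t]$. Then $R\in\Lambda$. Let $Z_e$ be the set of pairs $(t,y)$ such that $\{e\}^t$ is total and codes a sequence $\langle(u_n,u'_n):n<\omega\rangle$ satisfying
\[u_n<^*u'_n\text{ for all }n\in y,\qquad u'_n<^*u_n\text{ for all }n\notin y.\]
Each $Z_e$ is in $\Gamma$. Applying Sublemma \ref{compare} to $y$ and its complement, we see that the $Z_e$ cover $R$.

The prewellordering property gives pairwise disjoint sets $Z'_e\subset Z_e$ in $\Gamma$ with the same union: reduce each $Z_e$ to $U$, and assign each point to the first $e$ at which the norm is least. By Lemma \ref{closure}, the complement of $R\cap Z'_e$ is in $\Gamma$, so $R\cap Z'_e\in\Lambda$.

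It follows that the reals $u_n$ arising from some $e$, some $(t,y)\in R\cap Z'_e$, and some $n\in y$ form a subset of $U$ in $\Lambda$. By Lemma \ref{bounded}, they all lie in some $U_\beta$ with $\beta<\kappa$. Let
\[D=\{(a,b):a\in U_\beta\text{ and }a<^*b\}.\]
Its complement is defined by ``$a\notin U_\beta$ or $b\leq^*a$,'' so $D\in\Lambda$. If $(t,y)\in R\cap Z'_e$, then $y=\{n:(u_n,u'_n)\in D\}$, which is recursive in $J_D(t)$.
\end{proof}

We can now prove part (1) of Lemma \ref{suslin}. Given $S$, choose $T$ so that $L[T]$ contains a code for each set of reals which is $\OD_S$ in $L(S,\R)$. Then $J_B(t)\in L[T,t]$ on a cone, for every set of reals $B\in L(S,\R)$. Let $D$ be given by Sublemma \ref{jump} for $T$. On a cone, $J_D(t)\notin L[T,t]$, since otherwise it would compute its own Turing jump. So $D\notin L(S,\R)$. By Wadge's lemma, every set of reals in $L(S,\R)$ reduces to $D$. Hence, $L(D,\R)$ contains a prewellordering of length $\Theta^{L(S,\R)}$, and this ordinal is less than $\kappa$.

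For part (2), fix $A\in\Lambda$.

\begin{sublemma}\label{chain}
There are sets of ordinals $S_n$, for $n<\omega$, such that $S_0$ is a code for $A$ and, for all $n$:
\begin{enumerate}
\item $L[S_{n+1}]$ contains $S_n$ and a code for each set of reals which is $\OD_{S_n}$ in $L(S_n,\R)$;
\item on a cone of $t$, $V_{\omega+4}\cap L[S_n,t]$ is countable in $L[S_{n+1},t]$.
\end{enumerate}
\end{sublemma}
\begin{proof}
We use $\dc$. Given $S=S_n$, choose $T=S_{n+1}$ satisfying (1) and such that $L[T]$ contains a code for the set $D$ of Sublemma \ref{jump}. On a cone, $\R\cap L[S,t]$ is countable in $L[T,t]$.

Let $t$ be in this cone, and suppose that an ordinal $\eta$ is countable in $L[T,t]$. Let $w$ be $\coll(\omega,\eta)$-generic over $L[T,t]$, and let $t'\geq_Tt$ be a real coding $t$ and $w$. The set $\Pw(\eta)\cap L[S,t]$ injects into the reals of $L[S,t']$, so it is countable in $L[T,t']=L[T,t][w]$. This extension preserves $\omega_1$, so the set is countable in $L[T,t]$. Finitely many applications give (2).
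\end{proof}

Fix a real $z_0$ which lies in all of these cones. Let $\alpha_n(d)$ be the cardinality of $V_{\omega+4}$ in $L[S_n,d]$, and put
\[\alpha(d)=\sup_n\alpha_n(d),\qquad\lambda_n=[\alpha_n]_\mu,\qquad\lambda=[\alpha]_\mu.\]
By countable completeness, $\lambda=\sup_n\lambda_n$. For $t\geq_Tz_0$, let $F_n(t)$ be the least real of $L[S_{n+1},t]$ which codes both an enumeration of $\R\cap L[S_n,t]$ and a wellordering of $\omega$ of type $\alpha_n(t)$. Then $F_n\in L(S_{n+1},\R)$.

There is a surjection $\pi_n:\R\to\lambda_n$ in $L(S_{n+1},\R)$. To see this, consider pairs $(P,m)$, where $P\geq_Tz_0$ is a pointed perfect tree and the rank of $m$ in the wellordering coded by $F_n(t)$ depends only on the degree of $t\in[P]$. Each pair determines an element of the ultrapower below $[\alpha_n]_\mu$. By Martin's lemma, every such element arises in this way. The comparison of two pairs is projective in $F_n$.

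Let $\Sigma$ be the class of all sets of the form
\[\{x:\exists y\ \forall n\ (x,y)\in D_n\},\]
where each $D_n$ belongs to some $L(S_k,\R)$. It is closed under continuous preimages, countable unions and intersections, and $\exists^\R$.

\begin{sublemma}\label{km}
Every wellfounded relation in $\Sigma$ has rank less than $\lambda^+$.
\end{sublemma}
\begin{proof}
Let $x\prec x'$ be defined by $\exists y\,\forall n\,(x,x',y)\in D_n$. Each $D_n$ is the section at a real $a_n$ of a set with a code in some $L[S_k]$. Let $c^n_d$ be the approximations to that set, computed in $L[S_k,d]$. On a cone, they are all codes on ordinals below $\alpha(d)$.

Define $\prec_d$ like $\prec$, but with the section of $E(c^n_d)$ at $a_n$ in place of $D_n$. Then $\prec_d$ is contained in $\prec$, and each instance of $\prec$ holds in $\prec_d$ on a cone. Writing $\mathrm{rk}_d$ for the rank function of $\prec_d$, we see that
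\[x\mapsto[d\mapsto\mathrm{rk}_d(x)]_\mu\]
is an order-preserving map from $\prec$ into the ordinals. It suffices to inject its range into $\lambda$.

Let $b_d\subset\alpha(d)$ canonically code $\langle(c^n_d,a_n):n<\omega\rangle$. If $w$ is $\coll(\omega,\alpha(d))$-generic over $L[b_d]$, then $\prec_d$ is $\Sigma^1_1$ in a real of $L[b_d][w]$. Its rank is therefore less than
\[\omega_1^{L[b_d][w]}=(\alpha(d)^+)^{L[b_d]}.\]
Let $i_d$ be the least injection in $L[b_d]$ from that rank into $\alpha(d)$. The ultraproduct of the $i_d$ gives the required injection.
\end{proof}

By the Coding Lemma, choose $\mathcal V_n\in L(S_{n+1},\R)$ whose sections include the $\pi_n$-preimages of all binary relations on $\lambda_n$. For $z=\langle z_n:n<\omega\rangle$, put
\[R_z=\bigcup_n\big\{(\pi_n(y),\pi_n(y')):(z_n,y,y')\in\mathcal V_n\big\}.\]
Every binary relation on $\lambda$ is of this form. Let $\WF$ be the set of $z$ such that $R_z$ is wellfounded.

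We claim that $\WF\notin\Sigma$. Otherwise, the relation which puts $(z,n,y)$ below $(z,n',y')$ when
\[z\in\WF\quad\text{and}\quad(\pi_n(y),\pi_{n'}(y'))\in R_z\]
would be a wellfounded relation in $\Sigma$ of rank at least $\lambda^+$. This contradicts Sublemma \ref{km}.

For $t\geq_Tz_0$, the sequence $\langle F_n(t):n<\omega\rangle$ gives a list $\langle O_i:i<\omega\rangle$ of all dense open subsets of $\omega^{<\omega}$ in $\bigcup_nL[S_n,t]$. Let $q_\varnothing=\varnothing$, and for $v\in\omega^{<\omega}$ let $q_{v^\frown j}$ be the first extension of $q_v{}^\frown j$ in $O_{|v|}$. Put $k_t(x)=\bigcup_iq_{x\upharpoonright i}$. Then $k_t$ is a continuous injection, each of its values is Cohen generic over every $L[S_n,t]$, and $k_t(x)$ is a Borel function of $x$ and $\langle F_n(t):n<\omega\rangle$. Consequently,
\[A^*=\{(t,k_t(x)):t\geq_Tz_0\text{ and }x\in A\}\]
belongs to $\Sigma$. So $\WF\not\leq_WA^*$. By Wadge's lemma, there is a continuous $f$ such that
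\[(t,g)\in A^*\quad\text{if, and only if,}\quad R_{f(t,g)}\text{ is illfounded.}\]

Choose a real $a$ such that, for each $n$, $\pi_n$ and $\mathcal V_n$ are ordinal definable from $S_{n+1}$ and $a$ in $L(S_{n+1},\R)$. Fix $t$ computing $z_0$, $a$, and a code for $f$. For $\xi,\zeta<\lambda$, put
\[G_{\xi\zeta}=\{x:(\xi,\zeta)\in R_{f(t,k_t(x))}\}.\]
We check that this set is open. Suppose that $(\xi,\zeta)$ belongs to the $n$th term of the union defining $R_{f(t,g)}$, where $g=k_t(x)$. By Sublemma \ref{chain}(1), this fact can be expressed in $L[S_{n+2},t][g]$ by a statement about $g$ with parameters in $L[S_{n+2},t]$. It is therefore forced by a finite initial segment of $g$. Since all values of $k_t$ are generic, it holds of $k_t(x')$ for all $x'$ near $x$.

Finally, $k_t$ is injective, so $x\in A$ if, and only if, $(t,k_t(x))\in A^*$. This happens if, and only if, there are ordinals $\xi_i<\lambda$ and integers $m_i$ such that, for all $i$, the neighborhood determined by $x\upharpoonright m_i$ is contained in $G_{\xi_{i+1}\xi_i}$. This is a closed condition on $(x,\vec\xi,\vec m)$. Hence, $A$ is Suslin, and Lemma \ref{suslin} is proved. \qed

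\section{Largest Suslin cardinals}\label{sectlsa}

It remains to show that, on a closed unbounded set, an ordinal $\gamma$ which is not active gives a model of $\lsa$. Note that $\Theta^{M_\beta}>\beta$, so $M_\beta$ contains every set of Wadge rank at most $\beta$. By the Coding Lemma, for infinite $\beta$ it also contains every tree on $\omega\times\beta$.

\begin{lemma}\label{club}
For each $\beta<\kappa$, there is $h(\beta)<\kappa$ such that:
\begin{enumerate}
\item some set of reals $B\notin M_\beta$ has Wadge rank ${<}h(\beta)$ and is $h(\beta)$-Suslin;
\item if $A\in M_\beta$ is a set of reals and $h(\beta)\leq\delta<\kappa$, then every prewellordering of reals which is $\OD_A$ in $M_\delta$ has length ${<}h(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{suslin}(1), there is $B\in\Lambda\setminus M_\beta$, and its Wadge rank is less than $\kappa$. By Lemma \ref{suslin}(2), $B$ is the projection of a tree $T$. The norms of the scale given by the leftmost branches of $T$ lie in $L(T,\R)$, so their lengths are bounded below $\kappa$. This gives (1).

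For (2), note that every set of reals in $M_\beta$ is Wadge reducible to $B$. Since $L(B,\R)\models\ad^+$, we may choose a code $c\in L(B,\R)$ for $B$. Let $\delta$ be at least the Wadge rank of $B$, so that $c\in M_\delta$. A prewellordering as in (2) is a section of a set which is $\OD_c$ in $M_\delta$. By Theorem \ref{facts}(2), applied in $M_\delta$, that set has a code which is ordinal definable in $V$ from $c$ and $\varphi$.

Choosing least such codes, we find one set of ordinals $S$ such that $L(S,\R)$ contains all of these prewellorderings, for all $A$ and $\delta$. Their lengths are less than $\Theta^{L(S,\R)}<\kappa$.
\end{proof}

Take each $h(\beta)$ least, and let $K$ be the set of nonzero limit ordinals $\gamma<\kappa$ which are closed under $h$. Since $\kappa$ is regular, $K$ is closed and unbounded.

\begin{lemma}\label{lsa}
If $\gamma\in K$ is not active, then $M_\gamma$ satisfies $\lsa$, and its largest Suslin cardinal is $\gamma$.
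\end{lemma}
\begin{proof}
Write $M=M_\gamma$; we know that $M\models\ad^+$. Let $\Lambda_\gamma$ be the class of sets of Wadge rank ${<}\gamma$. By Lemma \ref{club}(1),
\[\Lambda_\gamma=\bigcup_{\beta<\gamma}\big(\Pw(\R)\cap M_\beta\big),\]
and each set in $\Lambda_\gamma$ is $\beta$-Suslin in $M$ for some $\beta<\gamma$. No single $\beta<\gamma$ works for all of them, because the $\beta$-Suslin sets lie in $M_\beta$. So the Suslin cardinals of $M$ are unbounded in $\gamma$.

As $\gamma<\Theta^M$, Theorem \ref{facts}(4) shows that $\gamma$ is a Suslin cardinal of $M$. Let $X\in M$ be $\gamma$-Suslin but not $\beta$-Suslin for any $\beta<\gamma$. Then $X\notin\Lambda_\gamma$.

Suppose that $M$ has a larger Suslin cardinal. Then some Suslin set of $M$ is not Wadge reducible to $X$, so the complement of $X$ reduces to it and is Suslin in $M$. Hence, every set projective in $X$ is Suslin in $M$. Consider
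\[R=\{(t,y):y\in C_{<\gamma}(t)\}.\]
This is a union of $\gamma$-many sets in $\Lambda_\gamma$, each of which is Wadge reducible to $X$. There is a prewellordering of length $\gamma$ projective in $X$, namely the Wadge order on the reductions to $X$ of the sets in $\Lambda_\gamma$. By the Coding Lemma, $R$ is projective in $X$.

Each $C_{<\gamma}(t)$ is wellorderable, hence countable. Uniformizing the complement of $R$, we obtain a function $F\in M$ such that $F(t)\notin C_{<\gamma}(t)$ for all $t$. Choose $t$ so that $F$ is ordinal definable in $M$ from $W_\gamma$ and $t$. Then
\[F(t)\in C_\gamma(t)\setminus C_{<\gamma}(t),\]
so $\gamma$ is active, a contradiction. Thus, $\gamma$ is the largest Suslin cardinal of $M$.

Finally, let $A\in\Lambda_\gamma$, say $A\in M_\beta$ with $\beta<\gamma$. Apply Lemma \ref{club}(2) with $\delta=\gamma$. Every prewellordering which is $\OD_A$ in $M$ has length less than $h(\beta)<\gamma$. So $\gamma$ belongs to the Solovay sequence of $M$.
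\end{proof}

By Theorem \ref{inactive}, stationarily many members of $K$ are not active. Lemma \ref{lsa} therefore gives part (3) of Theorem \ref{structure}, and with it Theorem \ref{main}.

\end{document}
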